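\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\Rm}{\mathbf R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}

\title[Stable blow-up for Schr\"odinger map flows]{Stable blow-up for Schr\"odinger map flows to K\"ahler manifolds: high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $d\ge500$, we prove that the Schr\"odinger map flow from $\R^d$ to the complex quadric of dimension $d$ blows up in finite time for a nonempty open set of smooth initial data. No symmetry is imposed. The singularity is of type II: a harmonic map concentrates at the scale $(T-t)^{1/\gamma}$, with an explicit $\gamma\in(1,2)$. The same happens on every compact K\"ahler manifold of dimension $d$, for a suitable metric in any given K\"ahler class. Thus the smallness assumption in the global theory cannot be replaced by a genericity assumption. The proof shows that about $d/3$ covariant time derivatives of the solution stay bounded in $H^1$ up to the singular time.
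\end{abstract}
\maketitle

\section{Introduction}

Let $(\N,J,h)$ be a compact K\"ahler manifold, isometrically embedded in a Euclidean space. For a map $u:\R^d\to\N$, let $D$ be the covariant derivative on $u^*T\N$ and let $\tau(u)=D_i\partial_iu$ be the tension field. The Schr\"odinger map flow is the Hamiltonian flow of the Dirichlet energy,
\begin{equation}\label{SL}
u_t=J\tau(u),\qquad u|_{t=0}=u_0 .
\end{equation}
Its scaling preserves the $\dot H^{d/2}$ norm, so it is energy supercritical for $d\ge3$. Given $Q\in\N$, let $\mathcal Q(\R^d,\N)$ be the set of maps with $u-Q\in H^m$ for all $m$.

We first review what is known. By Ding--Wang \cite{DW} and McGahagan \cite{Mc}, each $u_0\in\mathcal Q(\R^d,\N)$ has a unique maximal solution $u\in C([0,T);\mathcal Q(\R^d,\N))$. If $T<\infty$, then $\|u(t)-Q\|_{H^m}$ is unbounded for every integer $m\ge \frac d2+10$. Data that are small in $\dot H^{d/2}$ give global solutions. This was proved for $\N=\mathbb S^2$ by Bejenaru--Ionescu--Kenig \cite{BIK} and Bejenaru--Ionescu--Kenig--Tataru \cite{BIKT}, and for all compact K\"ahler targets by Li \cite{Li1,Li2}.

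For large data, Ding \cite{Ding} predicted singularities when $d\ge2$. Singular solutions from $\R^2$ to $\mathbb S^2$ were constructed in the equivariant class by Merle--Rapha\"el--Rodnianski \cite{MRR}, Perelman \cite{Pe} and Jendrej--Xu--Yuan--Zhao \cite{JXYZ}. These solutions are special. Even among equivariant maps, the data of \cite{MRR} have codimension one, and those of \cite{JXYZ} have codimension $2L-1$ with $L\ge1$. It thus remained possible that generic smooth data are global. We know of no open set of data leading to blow-up for \eqref{SL}, in any dimension or for any target. In this paper we construct one.

Our main target is the complex quadric $\mathbf Q^d\subset\mathbb{CP}^{d+1}$, a compact Hermitian symmetric space. We view it as the Grassmannian of oriented planes in $\R^{d+2}$,
\[
\mathbf Q^d=\{e\wedge f:\ e,f\text{ orthonormal}\}\subset\Lambda^2\R^{d+2},
\]
with the induced metric and with the complex structure given by $e\wedge f\mapsto[e+if]$. The group $SO(d+2)$ acts by holomorphic isometries. Let $e_0,\dots,e_{d+1}$ be the standard basis, identify $\R^d$ with the span of $e_1,\dots,e_d$, and put $Q=e_0\wedge e_{d+1}$. In Section 2 we recall a smooth harmonic map $U:\R^d\to\mathbf Q^d$ which is asymptotic at infinity to the cone $U_\infty(x)=e_0\wedge x/|x|$. Set
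\[
\gamma=\tfrac12\big(d-2-\sqrt{d^2-8d+8}\big),\qquad k=\lceil d/3\rceil .
\]

\begin{Theorem}\label{T1}
Let $d\ge500$ and $\N=\mathbf Q^d$. There are a smooth map $u_*$, equal to $Q$ outside a ball, and $\eta>0$ with the following property. If $u_0\in\mathcal Q(\R^d,\N)$ and $\|u_0-u_*\|_{H^{2k+1}}<\eta$, then the solution of \eqref{SL} blows up at a finite time $T$. More precisely, there are $C^1$ functions $\la(t)>0$, $\xi(t)\in\R^d$, $g(t)\in SO(d+2)$ and a constant $c>0$ such that, as $t\to T$,
\begin{equation}\label{rate}
\la(t)=(c+o(1))(T-t)^{1/\gamma},\qquad \xi(t)\to\xi_T,\qquad g(t)\to g_T,
\end{equation}
and for $|x-\xi(t)|\le1$ and $j=0,1,2$,
\begin{equation}\label{prof}
\Big|\nabla^j\Big(u(t,x)-g(t)U\Big(\frac{x-\xi(t)}{\la(t)}\Big)\Big)\Big|\le C\big(\la(t)+|x-\xi(t)|\big)^{\frac1d-j}.
\end{equation}
Moreover, $\la(t)\|\nabla u(t)\|_{L^\infty}\to\|\nabla U\|_{L^\infty}$ and $\|u(t)\|_{\dot H^{d/2}}\to\infty$. The map $u(t)-Q$ converges in $H^1$, and the limit map has the tangent cone $g_TU_\infty$ at $\xi_T$.
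\end{Theorem}

The mechanism uses only a contractible part of the quadric, so it does not depend on the topology or the complex structure of the target.

\begin{Theorem}\label{T2}
Let $\N$ be any compact K\"ahler manifold of complex dimension $d\ge500$. Every K\"ahler class of $\N$ contains a metric for which, with a suitable base point, a nonempty $H^{2k+1}$-open subset of $\mathcal Q(\R^d,\N)$ consists of data that blow up in finite time, with $\|\nabla u(t)\|_{L^\infty}\sim(T-t)^{-1/\gamma}$.
\end{Theorem}

{\bf Remark 1.1.} Since $\gamma<2$, the blow-up is faster than the self-similar rate. By scaling, it occurs on open sets of data with arbitrarily small energy. The number $500$ is not optimized, but the method needs $d$ to be large. We do not treat low dimensions or the target $\mathbb S^2$.

{\bf Remark 1.2.} The profile and the rate in Theorem \ref{T1} come from the corotational harmonic map heat flow into $\mathbb S^d$, studied by Biernat \cite{Bi}, Biernat--Seki \cite{BS} and Ghoul--Ibrahim--Nguyen \cite{GIN}. The last paper proves stability within the corotational class. Type II blow-up of finite codimension is known for the radial supercritical NLS \cite{MRR2} and for the nonradial heat equation \cite{Co}. Stability without symmetry was recently proved for \emph{self-similar} blow-up of wave maps \cite{DM} and of a defocusing NLS \cite{OA}.

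{\bf Notations.} Until the proof of Theorem \ref{T2}, $\N=\mathbf Q^d$ and $d\ge500$. We put $\sigma=1/d$. The number $\gamma$ is the smaller root of $\gamma(d-2-\gamma)=d-1$, so $\gamma-1=2/(d-3-\gamma)$ and
\[
1+\sigma<\gamma<1.01 .
\]
The letter $C$ denotes constants depending only on $d$. Repeated indices are summed, and $B_r=B(0,r)$. Sections of $u^*T\N$ are regarded as functions with values in $\Lambda^2\R^{d+2}$. We write $\II$ for the second fundamental form and $\Rm$ for the curvature tensor, which is parallel. The bracket $\ip\cdot\cdot$ denotes the pointwise or the $L^2$ inner product, according to the context.

\subsection{Covariant time derivatives}
The Jacobi operator of a map $u$ is
\[
H=H_u=-D_iD_i-V,\qquad Vf=\Rm(f,\partial_iu)\partial_iu .
\]
For a time-dependent map put $w_1=u_t$ and $w_{j+1}=D_tw_j$. Then $D_t\tau(u)=-Hw_1$, and
\begin{equation}\label{comm}
\begin{split}
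-[D_t,H]f={}&2\Rm(w_1,\partial_iu)D_if+\Rm(D_iw_1,\partial_iu)f+\Rm(w_1,\tau(u))f\\
&+\Rm(f,D_iw_1)\partial_iu+\Rm(f,\partial_iu)D_iw_1 .
\end{split}
\end{equation}
Hence $D_t^j\tau(u)=-Hw_j-F_j$, where $F_1=0$ and $F_{j+1}=D_tF_j+[D_t,H]w_j$. By induction, $F_j$ is a universal sum of terms of the following form. A parallel tensor is applied to some spatial covariant derivatives of $u$ and to factors
\begin{equation}\label{Fj}
D^{a_1}w_{j_1},\dots,D^{a_m}w_{j_m},\qquad m\ge2,\quad j_i\ge1,\quad j_1+\dots+j_m=j,
\end{equation}
and the term contains exactly two spatial derivatives in total. A solution of \eqref{SL} satisfies
\begin{equation}\label{lad}
\tau(u)=-Jw_1,\qquad Hw_j+F_j=Jw_{j+1}\quad(j\ge1).
\end{equation}
In particular, $w_j(t)$ is a differential expression of order $2j$ in $u(t)$.

\subsection{Road map for the proof of Theorem \ref{T1}}
Write $\rho\approx\la+|x-\xi|$. If $\la^\gamma$ is an affine function of time, the $j$-th time derivative of the bubble has size about $\rho^{-j\gamma}$. For $j\le k$ this is bounded in $H^1_{loc}$ as $\la\to0$. On the other hand, $k$ time derivatives in $H^1$ correspond to $2k+1$ spatial derivatives, which is well above $d/2$. So we can hope to bound a subcritical quantity through the blow-up, with no approximate solution subtracted.

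{\bf Step 1.} We show that every Jacobi field of $U$ that does not grow comes from a symmetry, and we deduce elliptic estimates which are uniform in $\la$ (Sections 2 and 3). The choice of target matters here. The Jacobi operator of $U$ does not commute with $J$, and $J$ applied to the scaling or translation modes produces no new singular modes.

{\bf Step 2.} We construct $u_*$ by solving \eqref{lad}, with $w_k=0$, as an elliptic system (Section 4).

{\bf Step 3.} Assuming bounds on $w_1,\dots,w_k$, we show that $u(t)$ stays near a bubble and that $\la^\gamma$ decreases at an almost constant speed (Section 5).

{\bf Step 4.} We recover these bounds from the Hessian energy $\ip{Hw_k}{w_k}$. Its derivative contains terms that are not integrable in time by direct estimates, and we control them by a virial inequality (Section 6).

Several of the tools have a history. Hardy's inequality was applied to the equator map by J\"ager--Kaul \cite{JK}. Weighted estimates near cones go back to \cite{CHS,LM}. Differentiation in time is used to estimate high Sobolev norms in \cite{PTV}, and the choice of data with bounded time derivatives follows a principle of Kreiss \cite{Kr}. Virial and Morawetz corrections to a high order energy appear in \cite{RS,MRR,JXYZ}.

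\section{Preliminaries on the quadric and the bubble}

A tangent vector at $e\wedge f$ has the form $X=e\wedge a+b\wedge f$ with $a,b\perp e,f$. Identifying it with the $d\times2$ matrix $(a,b)$, the curvature of the Grassmannian is
\[
\Rm(X,Y)Z=(XY^{t}-YX^{t})Z+Z(Y^{t}X-X^{t}Y).
\]
Thus $|\Rm(X,Y)Z|\le4|X||Y||Z|$, and for $Y=(y,0)$,
\begin{equation}\label{curv}
\Rm(X,Y)Y=\big(|y|^2a-\ip ay y,\ \ip by y\big),\qquad \ip{\Rm(X,Y)Y}X\le|X|^2|Y|^2 .
\end{equation}
The set $\{e_0\wedge P: P\in\mathbb S^d\subset e_0^\perp\}$ is a totally geodesic unit sphere. Along it, the connection acts on $a$ and on $b$ separately, as the Levi-Civita connection of $\mathbb S^d$.

Let $r=|x|$ and $\omega=x/r$, and let a dot denote $r\partial_r$. The map
\[
U(x)=e_0\wedge\big(\sin\varphi(r)\,\omega+\cos\varphi(r)\,e_{d+1}\big)
\]
is harmonic when $\ddot\varphi+(d-2)\dot\varphi=(d-1)\sin\varphi\cos\varphi$. We take the solution that is odd and analytic near $r=0$, with $\varphi'(0)>0$. It is unique up to scaling, and $U$ is real analytic; see \cite{Bi,GIN}. Put $\nu=e_0\wedge e_{d+1}$, regarded as a tangent vector along $U_\infty$.

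\begin{Lemma}\label{bub}
We have $0<\varphi<\pi/2$ and
\begin{equation}\label{Ub}
r^2|\nabla U|^2\le d-1,\qquad |x\cdot\nabla U|\le\gamma/2,\qquad r^2|x^jD_j\nabla U|^2\le d+3 .
\end{equation}
After a rescaling, which we fix from now on, we have as $r\to\infty$
\begin{equation}\label{Ua}
\nabla^j(U-U_\infty)=O(r^{-\gamma-j}),\qquad Z_0:=-x\cdot\nabla U=\gamma r^{-\gamma}\nu+O(r^{-2\gamma}).
\end{equation}
\end{Lemma}
\begin{proof}
The function $q=\dot\varphi/(\sin\varphi\cos\varphi)$ is $r\partial_r\log\tan\varphi$. It tends to $1$ as $r\to0$, and
\[
\dot q=d-1-(d-2)q-q^2\cos2\varphi=-\big(d-2+(q+1)\cos2\varphi\big)(q-1)+2\sin^2\varphi .
\]
The second form shows that $q>1$ for small $r$. While $0<\varphi<\pi/2$, we have $\dot q>0$ at $q=1$, and $\dot q=-2\gamma^2\cos^2\varphi<0$ at $q=\gamma$. So $1<q<\gamma$ and $\varphi<\pi/2$ for all $r$, and $\cos\varphi=O(r^{-1})$.

The equation can also be written $\dot q=(\gamma-q)(d-2-\gamma-q)-2q^2\cos^2\varphi$, which gives $\gamma-q=O(r^{-2})$. After rescaling, $\cot\varphi=r^{-\gamma}(1+O(r^{-2}))$. Differentiating the equations for $q$ and $\varphi$ yields \eqref{Ua}.

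The three left sides in \eqref{Ub} are
\[
\dot\varphi^2+(d-1)\sin^2\varphi,\qquad \dot\varphi,\qquad (\ddot\varphi-\dot\varphi)^2+(d-1)\sin^2\varphi\,(q\cos^2\varphi-1)^2 .
\]
The bounds follow from $\dot\varphi\le\gamma\sin\varphi\cos\varphi$ and $|\ddot\varphi-\dot\varphi|\le\frac12(d-1)(\gamma-1)\le2$.
\end{proof}

Scaling, translations and rotations give Jacobi fields of $U$. Let
\[
\K=\mathrm{span}\{Z_0,\ \partial_1U,\dots,\partial_dU,\ \Omega U:\ \Omega\in\mathfrak{so}(d+2)\}.
\]
The Jacobi operator of the cone is $H_\infty=-\partial_r^2-\frac{d-1}r\partial_r+r^{-2}L$, where $L$ is self-adjoint on $\mathbb S^{d-1}$. We call $\mu$ an \emph{indicial root} if $\mu(\mu+d-2)$ is an eigenvalue of $L$. These are the degrees of the homogeneous solutions of $H_\infty z=0$.

\begin{Lemma}\label{spec}
The indicial roots in $(2-d+\gamma,\sigma]$ are $-\gamma$, $-1$ and $0$. The corresponding homogeneous solutions are spanned by $r^{-\gamma}\nu$, by the $\partial_jU_\infty$, and by the $\Omega U_\infty$, respectively. These fields are linearly independent when $\Omega$ runs through a basis.
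\end{Lemma}
\begin{proof}
Split $a$ and $b$ into parts tangent and normal to the equator $\mathbb S^{d-1}$. The eigenvalues of $-\Delta$ on $\mathbb S^{d-1}$ are $0$, $d-1$, and numbers $\ge2d$. The first two have multiplicities $1$ and $d$. The eigenvalues of $\nabla^*\nabla$ on vector fields are $1$, $d-2$, and numbers $\ge d+2$. The first two have multiplicities $d$ and $\binom d2$. By \eqref{curv}, $L$ is the direct sum of four operators:
\[
\begin{array}{l|l|l|l}
\text{component}&\text{operator}&\text{eigenvalues}\le0\ \text{[multiplicity]}&\text{others}\\\hline
a\text{ normal}&-\Delta-(d-1)&1-d\ [1],\quad 0\ [d]&\ge d+1\\
a\text{ tangent}&\nabla^*\nabla-(d-2)&3-d\ [d],\quad 0\ [\binom d2]&\ge4\\
b\text{ normal}&-\Delta&0\ [1]&\ge d-1\\
b\text{ tangent}&\nabla^*\nabla-1&0\ [d]&\ge d-3
\end{array}
\]
The eigenvalues $1-d$, $3-d$, $0$ have larger roots $-\gamma$, $-1$, $0$. An eigenvalue $\ge4$ has larger root greater than $\sigma$. All smaller roots are at most $2-d+\gamma$.

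The $\partial_jU_\infty$ are $d$ independent solutions of degree $-1$. The kernel of $L$ has dimension $\binom d2+2d+1=\dim\mathfrak{so}(d+2)$. If $\Omega U_\infty=0$, then $\Omega$ annihilates every plane $e_0\wedge\omega$, so it preserves the line through $e_0$. It therefore kills $e_0$ and all $\omega$, and $\Omega=0$. So the $\Omega U_\infty$ fill the kernel.
\end{proof}

By \eqref{Ua} and analyticity, the listed generators of $\K$ are independent on $B_1$. We will use the exponents
\[
\mu_0=\sigma,\qquad\mu_1=\sigma-\gamma,\qquad\mu_j=-j\gamma\quad(2\le j\le k-1).
\]
They all exceed $2-d+\gamma$, and none is an indicial root. Put $\K_0=\K$, $\K_1=\R Z_0$, and $\K_j=\{0\}$ for $j\ge2$.

\begin{Lemma}\label{liou}
If $H_Uz=0$ on $\R^d$ and $|z|\le C(1+r)^{\mu_j}$, then $z\in\K_j$. A solution of $H_Uz=0$ in a ball that vanishes on the boundary is zero.
\end{Lemma}
\begin{proof}
By \eqref{curv} and \eqref{Ub}, $-\Delta|z|\le(d-1)r^{-2}|z|$ where $z\ne0$. Let $\beta=1.1$. At a positive interior maximum of $r^\beta|z|$ we would have $-\Delta|z|\ge\beta(d-2-\beta)r^{-2}|z|$. This is impossible, since $\beta(d-2-\beta)>d-1$. This proves the second claim. It also shows that an entire solution which is $O(r^{-3/2})$ vanishes, which covers $j\ge2$.

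Suppose that $z=O(r^m)$ is a solution. Identify the bundles of $U$ and $U_\infty$ near infinity by parallel transport. Schauder estimates and \eqref{Ua} give $H_\infty z=O(r^{m-\gamma-2})$, with corresponding bounds for the derivatives. Let $m'\in(m-\gamma,m)$ not be an indicial root. By separation of variables (see \cite{LM}), $z$ is a sum of homogeneous solutions with degrees in $(m',m]$, plus $O(r^{m'})$.

For $j=0$, apply this with $(m,m')$ equal to $(\sigma,-\frac12)$, $(-\frac12,\sigma-\gamma)$ and $(\sigma-\gamma,-\frac32)$ in turn. By Lemma \ref{spec} and \eqref{Ua}, we remove the homogeneous term by subtracting first some $\Omega U$, then a combination of the $\partial_iU$, and finally a multiple of $Z_0$. What remains is $O(r^{-3/2})$, hence zero. For $j=1$ only the last step is needed.
\end{proof}

\section{Weighted elliptic estimates}

For $p=(\la,\xi,g)$ put
\[
U^p(x)=gU\Big(\frac{x-\xi}\la\Big),\qquad r=|x-\xi|,\qquad\rho=\min\big\{1,(\la^2+r^2)^{1/2}\big\}.
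\]
Let $H_p$ be the Jacobi operator of $U^p$. The spaces $\K_j$ are carried to spaces $\K_j^p$ of Jacobi fields of $U^p$. We use the basis
\[
Z_0^p=\la^{-\gamma}gZ_0\Big(\frac{x-\xi}\la\Big),\qquad\partial_iU^p,\qquad g\Omega g^{-1}U^p,
\]
and write $|K|$ for the norm of the coefficients of $K\in\K^p_j$. As $\la\to0$ with $\xi=0$ and $g=I$, this basis converges away from the origin to a basis of the homogeneous solutions in Lemma \ref{spec}.

By a \emph{rescaled ball} we mean $B(x,\rho(x)/4)$, dilated by the factor $1/\rho(x)$. On rescaled balls all derivatives of $U^p$ are bounded, uniformly in $p$.

\subsection{H\"older estimates}
On a given ball, let $|f|_{m,\mu}$ be the supremum over $x$ of $\rho(x)^{-\mu}$ times the $C^{m,1/2}$ norm of $f$ on the part of the rescaled ball that lies in the given ball.

\begin{Lemma}\label{hol}
Let $B=B(\xi,1)$ or $B(\xi,4)$, let $0\le j\le k-1$, and let $\la$ be small. Write a section $f\in C^{2,1/2}(\overline B)$ of $(U^p)^*T\N$ as $f=K+z$, where $K\in\K_j^p$ and $z\perp\K_j^p$ in $L^2(B(\xi,\la))$. Then
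\[
|K|+|z|_{2,\mu_j}\le C\big(|H_pf|_{0,\mu_j-2}+\|f\|_{C^{2,1/2}(\partial B)}\big).
\]
Moreover, the Dirichlet problem for $H_p$ on $B$ is uniquely solvable.
\end{Lemma}
\begin{proof}
Solvability follows from Lemma \ref{liou} and the Fredholm alternative. For the estimate we may take $\xi=0$ and $g=I$, and we write $\mu=\mu_j$. Suppose that $\la_n\to0$ and $|K_n|+|z_n|_{2,\mu}=1$, while the right side tends to zero.

Along a subsequence, $f_n$, $K_n$, $z_n$ converge in $C^2_{loc}(\overline B\setminus\{0\})$ to $f$, $K$, $z$. We have $H_\infty f=0$, $f|_{\partial B}=0$, and $|f|\le C(r^{-\gamma}+r^\mu)$. Expand $f$ in eigensections of $L$. The bound at the origin excludes the smaller indicial roots, so the boundary condition gives $f=0$. Then $K=-z$ is $O(r^\mu)$ and is a sum of homogeneous solutions of degrees less than $\mu$. Hence $K=z=0$ and $|K_n|\to0$.

By Schauder estimates there are points $x_n$ with $\rho(x_n)^{-\mu}|z_n(x_n)|\ge c>0$, and by the previous paragraph $x_n\to0$. Pass to a further subsequence. If $\rho(x_n)/\la_n$ is bounded, then $\la_n^{-\mu}z_n(\la_n\,\cdot)$ converges to a nonzero Jacobi field of $U$ which is $O((1+r)^\mu)$ and orthogonal to $\K_j$ on $B_1$. This contradicts Lemma \ref{liou}. If $\rho(x_n)/\la_n\to\infty$, rescaling by $\rho(x_n)$ gives a nonzero solution of $H_\infty z=0$ on $\R^d\setminus\{0\}$ with $|z|\le Cr^\mu$. This is impossible, because $\mu$ is not an indicial root.
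\end{proof}

Suppose that $u=\exp_{U^p}v$ on $B$ and that $|v|_{2,\sigma}$ is small. For a section $w$ of $u^*T\N$, let $w^\flat$ be its parallel transport to $U^p$ along the geodesics $\exp_{U^p}(sv)$. This commutes with $J$. Taylor's formula on rescaled balls gives
\begin{equation}\label{tay}
\begin{split}
|\tau(u)^\flat+H_pv|_{0,\sigma-2}&\le C|v|_{2,\sigma}^2,\\
|(H_uw)^\flat-H_pw^\flat|_{0,\mu+\sigma-2}&\le C|v|_{2,\sigma}|w^\flat|_{2,\mu},
\end{split}
\end{equation}
together with the corresponding Lipschitz estimates. If $|v|_{2,\sigma}\le\delta$ and $\delta=\delta(d)$ is small, then \eqref{curv} and \eqref{Ub} give, for $r\le1$,
\begin{equation}\label{ub}
r|\nabla u|\le\sqrt d,\quad |(x-\xi)\cdot\nabla u|\le1,\quad r|(x-\xi)^jD_j\nabla u|\le2\sqrt d,\quad\ip{Vf}f\le\frac d{r^2}|f|^2 .
\end{equation}

\subsection{Sobolev estimates}
Define
\[
\|w\|_{n,\beta}^2=\sum_{i\le n}\int_{\R^d}\rho^{2\beta+2i-d}|\nabla^iw|^2\,dx .
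\]
This is comparable to the sum of $\rho^{2\beta}\|w\|_{H^n}^2$ over a covering by rescaled balls with bounded overlap. It decreases in $\beta$, and it controls $|w|_{m,-\beta}$ when $n>m+1+d/2$. For the map itself, let $[u]_n$ be the supremum of its $H^n$ norms on rescaled balls, plus $\|u-Q\|_{H^n(r>1)}$.

\begin{Lemma}\label{sob}
Assume \eqref{ub} and $[u]_{2k}\le M$. For $1.1\le\beta\le d/2$, $2\le n\le2k-1$, and sections $w\in\bigcap_mH^m$,
\begin{align}
\|w\|_{n,\beta}&\le C(M)\big(\|Hw\|_{n-2,\beta+2}+\|w\|_{L^2}\big),\label{ell}\\
\|w\|_{1,\frac d2-1}^2&\le C(M)\big(|\ip{Hw}w|+\|w\|_{L^2}^2\big).\label{coer}
\end{align}
\end{Lemma}
\begin{proof}
Let $m=\beta+1-d/2$ and $f=\rho^mw$. We have $|\nabla\rho|\le\rho/r$, and $|V|\le C(M)$ for $r\ge1$. Also $\frac14(d-2)^2-m^2=\beta(d-2-\beta)\ge d+1$. Hardy's inequality and \eqref{ub} give
\[
\int\rho^{2m}\ip{Hw}w=\int|Df|^2-m^2\frac{|\nabla\rho|^2}{\rho^2}|f|^2-\ip{Vf}f\ge\int\frac{|f|^2}{r^2}-C(M)\|w\|_{L^2}^2 .
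\]
The left side is at most $\|Hw\|_{0,\beta+2}\|w\|_{0,\beta}$, so $\|w\|_{0,\beta}$ is bounded by the right side of \eqref{ell}. On rescaled balls, $H$ is $-\Delta$ plus lower order terms whose coefficients are bounded in the algebra $H^{2k-2}$. Interior estimates now give \eqref{ell}. The case $m=0$, together with $4d/(d-2)^2<\frac12$, gives \eqref{coer}.
\end{proof}

The next lemma is proved in the Appendix.

\begin{Lemma}\label{prod}
Let $S\in\{2k,2k+1\}$, $[u]_S\le M$ and $n+2j\le S$. A term $F$ of $F_j$ with the factors \eqref{Fj} satisfies, for any real $b_1,\dots,b_m$,
\[
\|F\|_{n,\,2+b_1+\dots+b_m}\le C(M,b)\prod_{i=1}^m\|w_{j_i}\|_{S-2j_i,\,b_i}.
\]
\end{Lemma}

We measure $w_j$, for $1\le j\le k$, with the indices
\[
n_j=2(k-j)+1,\qquad\beta_j=\max\Big\{\frac{6j}5-\frac1{10},\ \frac d2-1-2(k-j)\Big\}.
\]
Then $j\gamma<\beta_j\le\frac d2-1$ and $\beta_{j+1}\le\beta_j+2$. Also
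\[
\beta_1=1.1,\quad\beta_2=2.3,\quad\beta_k=\tfrac d2-1,\quad\beta_{k-1}=\beta_k-2,\quad\beta_{k-2}=\beta_k-4 .
\]
The formula for $\beta_j$ is convex in $j$ and equals $-\frac1{10}$ at $j=0$. Hence the indices in \eqref{Fj} satisfy
\begin{equation}\label{conv}
\sum_i\beta_{j_i}\le\beta_j-\frac{m-1}{10},\qquad\sum_i\beta_{j_i}\le\beta_1+\beta_{j-1}.
\end{equation}
If $j=k$ and all $j_i\le k-2$, the factors can be divided into two groups whose index sums lie in $[2,k-2]$. In this case
\begin{equation}\label{conv2}
\sum_i\beta_{j_i}\le\beta_2+\beta_{k-2}.
\end{equation}
Our main norm and its lower order version are
\[
\B=[u]_{2k+1}+\sum_{j=1}^k\|w_j\|_{n_j,\beta_j},\qquad\B^-=[u]_{2k}+\sum_{j=1}^{k-1}\|w_j\|_{n_j-1,\,\beta_j+\frac1{20}} .
\]

\section{Construction of the initial data}

\begin{Proposition}\label{data}
Let $\ep$ and $\la_0$ be small, and let $p=(\la_0,0,I)$. There is a smooth map $u_*$, equal to $Q$ outside $B_5$, such that the following hold when the $w_j$ are computed from $u_*$ by \eqref{lad}.
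\begin{enumerate}
\item $\B\le C$, uniformly in $\ep$ and $\la_0$.
\item On $B_2$ we have $u_*=\exp_{U^p}v$, with $v\perp\K^p$ on $B_{\la_0}$ and $|v|_{2,\sigma}+|w_1|_{0,\sigma-2}\le C\ep$.
\item On $B_2$ we have $w_1^\flat=\alpha Z_0^p+z$, with $z\perp Z_0^p$ on $B_{\la_0}$ and $|\alpha+\ep|\le C\ep^2$.
\item The image of $u_*$ lies within $C\ep$ of the hemisphere $\overline{U(\R^d)}$.
\end{enumerate}
\end{Proposition}
\begin{proof}
We work on $B_4$ with sections of $(U^p)^*T\N$. For $0\le j\le k-1$, let $Y_j$ be the space with norm $|\cdot|_{0,\mu_j-2}$. For $j\ge1$, let $X_j$ be the space with the norm $|K|+|z|_{2,\mu_j}$ of Lemma \ref{hol}. Let $X_0$ consist of the sections orthogonal to $\K^p$ on $B_{\la_0}$, with norm $|\cdot|_{2,\sigma}$.

Lemma \ref{hol} gives uniformly bounded right inverses $\mathcal T_j:Y_j\to X_j$ of $H_p$. We solve the Dirichlet problem with zero boundary values, and for $j=0$ we discard the component $K$. For $j\ge1$ the norm of $X_j$ controls $|\cdot|_{2,-j\gamma}$. Since $\gamma+\sigma<2$, the inclusions $X_{j+1}\subset Y_j$ are uniformly bounded.

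We look for $u=\exp_{U^p}v$ and sections $w_j$, with $f_j=w_j^\flat$ and $w_k=0$, that satisfy \eqref{lad} for $j\le k-1$. These equations read
\[
H_pv=Jf_1+G_0,\qquad H_pf_j=Jf_{j+1}+G_j\quad(1\le j\le k-1),
\]
where $G_0=H_pv+\tau(u)^\flat$ and $G_j=H_pf_j-(H_uw_j+F_j)^\flat$. Let $\Xi=(v,f_1,\dots,f_{k-1})$ be small in $\prod X_j$. By \eqref{tay} and \eqref{Fj}, $\|G_j\|_{Y_j}\le C\|\Xi\|^2$, and the Lipschitz constant of $G_j$ is $O(\|\Xi\|)$. Consider the system
\begin{gather*}
v=\mathcal T_0(Jf_1+G_0),\qquad f_1=-\ep Z_0^p+\mathcal T_1(Jf_2+G_1),\\
f_j=\mathcal T_j(Jf_{j+1}+G_j)\quad(2\le j\le k-1).
\end{gather*}
Its linear part is the identity minus a uniformly bounded nilpotent operator. The contraction principle gives a solution with
\[
\|v\|_{X_0}\le C\ep,\qquad\|f_1+\ep Z_0^p\|_{X_1}+\sum_{j\ge2}\|f_j\|_{X_j}\le C\ep^2 .
\]

The term $F_j$ involves only $u,w_1,\dots,w_{j-1}$. So interior Schauder estimates on rescaled balls, applied in the order $u,w_1,\dots,w_{k-1}$, gain one derivative in each round. They bound $|v|_{m,\sigma}$ and $|f_j|_{m,-j\gamma}$ on $B_3$ for every $m$, uniformly in $\la_0$.

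On $B_4$ let $u_*=\exp_{U^p}(\chi v)$, where the cutoff $\chi$ equals $1$ on $B_2$ and is supported in $B_3$. Outside $B_4$, use the formula for $U^p$ with the angle $\varphi(r/\la_0)$ multiplied by a cutoff that equals $1$ near $B_4$ and is supported in $B_5$. On $B_2$, the recursion \eqref{lad} returns the sections $w_1,\dots,w_k$ just constructed. Outside $B_1$ all derivatives of $u_*$ are uniformly bounded. Since $\beta_j>j\gamma$, we obtain (1). The other claims are clear from the construction.
\end{proof}

\section{Estimates for the bubble}

\subsection{Setting of the bootstrap}
We choose constants in the order $\delta,\ep,A,\la_0,\eta$, with $A$ large and the others small. Constants $C_A$ may depend on $d,\delta,\ep,A$. We write $o(1)$ for a quantity that tends to zero as $\la_0\to0$ while the earlier constants, and any auxiliary radius $r_0$, are fixed. All such bounds are uniform in $t$ and $u_0$.

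Put $\tilde u(y)=g^{-1}u(\xi+\la y)$. We determine $p=(\la,\xi,g)$ by
\begin{equation}\label{orth}
\int_{B_1}\ip{\exp_U^{-1}\tilde u}Z\,dy=0\qquad(Z\in\K).
\end{equation}
In the variables $(d\la/\la,\,d\xi/\la,\,g^{-1}dg)$, the derivative of the left side is, up to signs, the Gram matrix of the basis of $\K$ on $B_1$, plus $O(\|\tilde u-U\|_{C^1(B_1)})$. So the implicit function theorem applies while $\tilde u$ is close to $U$.

For fixed $\la_0$, the parameters and the quantities in Proposition \ref{data} depend continuously on $u_0\in H^{2k+1}$. We take $\eta\le\la_0$ so small that the bounds in that proposition hold for $u_0$, with larger constants $C$, and that $\la(0)\le\frac32\la_0$ and $|\xi(0)|+|g(0)-I|\le\la_0$.

On $B(\xi(t),1)$ we write
\[
u=\exp_{U^p}v,\qquad w_1^\flat=\alpha(t)Z_0^p+z,
\]
where $v\perp\K^p$ and $z\perp Z_0^p$ on $B(\xi,\la)$. H\"older norms are taken on $B(\xi(t),1)$. Suppose that on $[0,T']$ the solution is smooth, $p(t)$ is $C^1$, and
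\begin{equation}\label{boot}
\B\le A,\qquad|v|_{2,\sigma}\le\delta,\qquad\alpha\le-\ep/2,\qquad\la\le2\la_0 .
\end{equation}

\begin{Proposition}\label{main}
For a suitable choice of the constants, \eqref{boot} implies that on $[0,T']$
\[
\B\le A/2,\qquad|v|_{2,\sigma}\le\delta/2,\qquad\alpha\le-2\ep/3,\qquad\la\le\la(0).
\]
\end{Proposition}

We assume \eqref{boot} throughout this section and the next. By Sobolev embedding,
\begin{equation}\label{pw}
|w_1|_{2,-1.1}+|w_2|_{0,-2.3}\le CA .
\end{equation}

\subsection{The parameters}

\begin{Lemma}\label{par}
We have $|\alpha|+|z|_{2,\sigma-\gamma}\le C_A$, and
\begin{equation}\label{mod}
\big|(\la^\gamma)'-\gamma\alpha\big|\le C_A\la^\sigma,\qquad|\xi'|/\la+|g'|\le C_A\la^{\sigma-\gamma}.
\end{equation}
Consequently $(\la^\gamma)'\le-\ep/4$, and for each fixed $\theta<\gamma$,
\begin{equation}\label{int}
\int_0^{T'}\la^{-\theta}\,dt=o(1),\qquad T'+|\xi|+|g-I|=o(1).
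\end{equation}
\end{Lemma}
\begin{proof}
We have $H_uw_1=Jw_2$. Lemma \ref{hol} with $j=1$, \eqref{tay} and \eqref{pw} give
\[
|\alpha|+|z|_{2,\sigma-\gamma}\le CA+C\delta|w_1^\flat|_{2,-\gamma}\le CA+C\delta\big(|\alpha|+|z|_{2,\sigma-\gamma}\big).
\]
We absorb the last term.

On $B_1$ we now have $\tilde u=U+O(\la^\sigma)$ in $C^1$, and
\[
\partial_t\tilde u=\alpha\la^{-\gamma}Z_0+\frac{\la'}\la\,y\cdot\nabla\tilde u+\frac{\xi'}\la\cdot\nabla\tilde u-g^{-1}g'\tilde u+O(C_A\la^{\sigma-\gamma}).
\]
Differentiate \eqref{orth}, use $y\cdot\nabla U=-Z_0$, and invert the Gram matrix. This gives
\[
\Big|\frac{\la'}\la-\alpha\la^{-\gamma}\Big|+\frac{|\xi'|}\la+|g'|\le C_A\la^{\sigma-\gamma},
\]
which is \eqref{mod}. By \eqref{boot}, $(\la^\gamma)'\le-\ep/4$ for small $\la_0$. Changing variables from $t$ to $\la^\gamma$ bounds the integral in \eqref{int} by $C(\theta)\ep^{-1}\la_0^{\gamma-\theta}$. The remaining claims are the cases $\theta=0$ and $\theta=\gamma-\sigma$.
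\end{proof}

\subsection{Lower order norms and the shape of the solution}

\begin{Lemma}\label{low}
For fixed $r_0>0$ and $1\le j\le k-1$,
\begin{equation}\label{out}
\|u(t)-u_0\|_{H^{2k}(|x|>r_0)}+\|w_j(t)-w_j(0)\|_{H^{n_j-1}(|x|>r_0)}=o(1).
\end{equation}
For small $\la_0$ we have $\B^-\le C$, with $C$ independent of $A$.
\end{Lemma}
\begin{proof}
The derivatives $\partial_tu=w_1$ and $\partial_tw_j=w_{j+1}+\II(w_1,w_j)$ are bounded in $L^2(|x|>r_0)$ by a constant depending on $A$ and $r_0$. Since $T'=o(1)$, the differences in \eqref{out} are $o(1)$ in $L^2$. Interpolation with $\B\le A$ gives \eqref{out}.

By \eqref{out} and Proposition \ref{data}(1), the region $|x|>2r_0$ contributes at most $C+o(1)$ to $\B^-$. The region $|x|\le2r_0$ contributes at most $CAr_0^{1/20}$ to the norms of the $w_j$, because of the extra weight. On a rescaled ball centered in this region, $u-U^p$ is $O(r_0^\sigma)$ in $L^\infty$ and $O(A)$ in $H^{2k+1}$. It is therefore at most $C_Ar_0^{\sigma/(2k+1)}$ in $H^{2k}$. Choose $r_0$ small in terms of $A$, and then $\la_0$ small.
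\end{proof}

\begin{Lemma}\label{shape}
We have $|v|_{2,\sigma}\le\delta/2$ and $\alpha(t)=\alpha(0)+o(1)\le-2\ep/3$.
\end{Lemma}
\begin{proof}
Since $\tau(u)=-Jw_1$ and $v\perp\K^p$, Lemma \ref{hol} with $j=0$ and \eqref{tay} give
\[
|v|_{2,\sigma}\le C\big(|w_1|_{0,\sigma-2}+\delta^2+\|v\|_{C^{2,1/2}(\partial B(\xi,1))}\big).
\]
By \eqref{int}, \eqref{out} and Proposition \ref{data}(2), the boundary term is at most $C\ep+o(1)$. The same holds for the part of $|w_1|_{0,\sigma-2}$ coming from $|x|>2r_0$. The remaining part is at most $CAr_0^{1/2}$ by \eqref{pw}. Hence
\[
|v|_{2,\sigma}\le C(\ep+\delta^2+Ar_0^{1/2})+o(1).
\]
This is at most $\delta/2$ when $\delta$, $\ep$, $r_0$, $\la_0$ are chosen small in this order.

Next fix $x$ with $|x|=2r_0$. By Lemma \ref{par} and \eqref{Ua},
\begin{equation}\label{read}
|x|^\gamma\ip{w_1(t,x)}\nu=\gamma\alpha(t)+O(C_Ar_0^\sigma)+o(1).
\end{equation}
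By \eqref{out}, the left side changes by $o(1)$ on $[0,T']$. Since $r_0$ is arbitrary, $\alpha(t)=\alpha(0)+o(1)$. Finally, $\alpha(0)=-\ep+O(\ep^2)$.
\end{proof}

\section{The top order estimate}

It remains to improve the bound on $\B$. The key quantity is
\[
\W^2=\|w_k\|_{1,\beta_k-0.55}^2=\int\rho^{-1.1}\big(|\nabla w_k|^2+\rho^{-2}|w_k|^2\big)\,dx .
\]
The direct bound $\W^2\le A^2\la^{-1.1}$ is not integrable in time up to the singularity. We will show that $\W^2$ is nevertheless integrable, with small integral.

\subsection{Bounds for the source terms}

\begin{Lemma}\label{src}
We have
\begin{align}
\|F_j\|_{n_j-2,\beta_j+2}&\le C\qquad(j\le k-1),\label{F1}\\
\|F_k\|_{1,\beta_k+1.1}&\le C_A,\label{F2}\\
\|F_k\|_{1,\beta_k+0.55}&\le C_A(1+\W).\label{F3}
\end{align}
\end{Lemma}
\begin{proof}
For \eqref{F1}, use Lemma \ref{prod} with $S=2k$ and $b_i=\beta_{j_i}+\frac1{20}$. The first inequality in \eqref{conv} gives $\sum b_i\le\beta_j$, and $\B^-\le C$ by Lemma \ref{low}.

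Next take $S=2k+1$ and $b_i=\beta_{j_i}$. The second inequality in \eqref{conv} gives \eqref{F2}, and also $\|F_{k-1}\|_{1,\beta_k-0.9}\le C_A$. Applying \eqref{ell} to $Hw_{k-1}=Jw_k-F_{k-1}$, we get
\begin{equation}\label{shift}
\|w_{k-1}\|_{3,\beta_{k-1}-0.55}\le C_A(1+\W).
\end{equation}
A term of $F_k$ containing $w_{k-1}$ has exactly one other factor of type \eqref{Fj}, namely $w_1$. We estimate it by \eqref{shift}, noting that $2+\beta_1+\beta_{k-1}-0.55=\beta_k+0.55$. By \eqref{conv2}, all other terms are bounded by $C_A$ in $\|\cdot\|_{1,\beta_k+0.3}$. This proves \eqref{F3}.
\end{proof}

\subsection{The virial inequality}

\begin{Lemma}\label{vir}
We have $\int_0^{T'}\W^2\,dt=o(1)$.
\end{Lemma}
\begin{proof}
Let $\ell=\la^{1/2}$. Let $\chi=\chi_0(r/\ell)$, where $\chi_0=1$ on $[0,1]$ and $\chi_0=0$ on $[2,\infty)$, and put $f=\chi w_k$. On the support of $f$ we have $\rho=(\la^2+r^2)^{1/2}\le3\ell$. Define
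\begin{gather*}
X=\rho^{-1/2}(x-\xi),\qquad\Gamma=D_X+\tfrac12\dv X,\\
M=\ip{J\Gamma f}f,\qquad I=\int\rho^{-1/2}|Df|^2 .
\end{gather*}
The operator $\Gamma$ is skew-adjoint and commutes with $J$, so $J\Gamma$ is symmetric. From $\|w_k\|_{1,\beta_k}\le A$ we get
\begin{equation}\label{size}
\|Df\|_{L^2}+\|f/\rho\|_{L^2}\le C_A,\qquad\|\Gamma f\|_{L^2}\le C_A\la^{1/4},\qquad|M|\le C_A\la^{3/4}.
\end{equation}

{\bf Step 1. Positivity.} Integration by parts gives
\[
\begin{split}
\ip{\Gamma f}{Hf}=\int&\ \partial_iX^j\ip{D_jf}{D_if}-\tfrac14(\Delta\dv X)|f|^2\\
&+\ip{\Rm(\partial_iu,\partial_Xu)f}{D_if}+\ip{\Rm(f,D_X\partial_iu)\partial_iu}f .
\end{split}
\]
The matrix $(\partial_iX^j)$ is at least $\frac12\rho^{-1/2}$. The function $\dv X=(d-\frac12)\rho^{-1/2}+\frac12\la^2\rho^{-5/2}$ is superharmonic. So the first line is at least $I/2$.

Since $\dv(r^{-2}X)\ge(d-\frac52)\rho^{-1/2}r^{-2}$, we have the Hardy inequality
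\begin{equation}\label{har}
\int\rho^{-1/2}r^{-2}|f|^2\le4(d-\tfrac52)^{-2}I .
\end{equation}
By \eqref{ub}, the two curvature terms are bounded pointwise by $4\sqrt d\,\rho^{-1/2}r^{-1}|f||Df|$ and $8d\,\rho^{-1/2}r^{-2}|f|^2$. For $d\ge500$ it follows that
\begin{equation}\label{pos}
\ip{\Gamma f}{Hf}\ge\Big(\frac12-\frac{8\sqrt d}{d-\frac52}-\frac{32d}{(d-\frac52)^2}\Big)I\ge\frac I{20}.
\end{equation}

{\bf Step 2. The derivative of $M$.} By \eqref{lad},
\[
D_tf=-JHf+G,\qquad G=-\chi JF_k+J[H,\chi]w_k+(\partial_t\chi)w_k .
\]
Therefore
\[
M'=-2\ip{\Gamma f}{Hf}+2\ip{J\Gamma f}G+\ip{JD_{\partial_tX}f}f+\ip{J\Rm(w_1,\partial_Xu)f}f .
\]
By Lemma \ref{par}, $|\la'|+|\xi'|\le C_A\la^{1-\gamma}$. Hence $|\partial_t\chi|\le C_A\la^{-\gamma}$ and $|\partial_tX|\le C_A\la^{1-\gamma}\rho^{-1/2}$.

The three parts of $G$ are bounded in $L^2$ by $C_A\la^{-0.1}$, $C_A\ell^{-1}$ and $C_A\la^{-\gamma}\ell$, the first by \eqref{F2}. So $\|G\|_{L^2}\le C_A\la^{1/2-\gamma}$. By \eqref{size} and \eqref{pw}, the last two terms in $M'$ are at most $C_A\la^{5/4-\gamma}$ and $C_A$. With \eqref{pos}, we obtain
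\[
M'\le-I/10+C_A\la^{3/4-\gamma}.
\]

{\bf Step 3. Integration.} Using $|\la'|/\la\le C_A\la^{-\gamma}$ and \eqref{size},
\[
(\la^{-3/5}M)'\le-\tfrac1{10}\la^{-3/5}I+C_A\la^{3/20-\gamma},\qquad|\la^{-3/5}M|\le C_A\la^{3/20}.
\]
By \eqref{int}, $\int_0^{T'}\la^{-3/5}I\,dt=o(1)$.

For $r\le\ell$ we have $f=w_k$ and $\rho^{-1.1}\le\la^{-3/5}\rho^{-1/2}$. For $r\ge\ell$ we have $\rho^{-1.1}\le\la^{-0.55}$. Also $|\nabla w_k|\le|Dw_k|+C|w_k|/\rho$. Together with \eqref{har}, this gives
\[
\W^2\le C\la^{-3/5}I+A^2\la^{-0.55}.
\]
Another use of \eqref{int} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
Since $D_tw_k=-J(Hw_k+F_k)$ and $\ip{Hw_k}{JHw_k}=0$,
\[
\frac d{dt}\ip{Hw_k}{w_k}=\ip{[D_t,H]w_k}{w_k}-2\ip{Hw_k}{JF_k}.
\]
By \eqref{comm} and \eqref{pw},
\[
|[D_t,H]w_k|\le C_A\big(\rho^{-2.1}|Dw_k|+\rho^{-3.1}|w_k|\big),
\]
so the first term is at most $C_A\W^2$ in absolute value. After one integration by parts, the second is at most $C\W\|F_k\|_{1,\beta_k+0.55}$. By \eqref{F3},
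\[
\Big|\frac d{dt}\ip{Hw_k}{w_k}\Big|\le C_A(1+\W^2).
\]
Similarly, by $|V|\le C\rho^{-2}$ and \eqref{F2},
\[
\Big|\frac d{dt}\|w_k\|_{L^2}^2\Big|=2\big|\ip{w_k}{JVw_k-JF_k}\big|\le C_A .
\]
By Lemma \ref{vir} and \eqref{int}, both $\ip{Hw_k}{w_k}$ and $\|w_k\|_{L^2}^2$ change by $o(1)$ on $[0,T']$. Initially they are at most $C$. Since $[u]_{2k}\le C$ by Lemma \ref{low}, \eqref{coer} gives $\|w_k\|_{1,\beta_k}\le C$.

We now descend through \eqref{lad}. By \eqref{ell}, \eqref{F1}, Lemma \ref{low} and $\beta_{j+1}\le\beta_j+2$,
\[
\|w_j\|_{n_j,\beta_j}\le C\big(\|w_{j+1}\|_{n_{j+1},\beta_{j+1}}+1\big)\qquad(j=k-1,\dots,1).
\]
Finally, $\Delta u=\II(\partial_iu,\partial_iu)-Jw_1$. Interior estimates, on rescaled balls and in the exterior region, give $[u]_{2k+1}\le C(1+\|w_1\|_{n_1,\beta_1})$.

Thus $\B\le C$ with $C$ independent of $A$, provided that $\la_0$ is small in terms of $A$. We take $A=2C$. The other three bounds were proved in Lemmas \ref{par} and \ref{shape}. \qed

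\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{T1}}
Let $[0,T)$ be the maximal interval of existence. By Proposition \ref{data}, the inequalities \eqref{boot} are strict at $t=0$. While they hold, $\|\nabla u\|_{L^\infty}\ge c/\la$. So on compact subintervals of $[0,T)$ the scale $\la$ stays away from zero, and \eqref{mod} bounds $p'$. The implicit function theorem, Proposition \ref{main} and continuity then show that \eqref{boot} holds on all of $[0,T)$.

Since $(\la^\gamma)'\le-\ep/4$, the time $T$ is finite. If $\la$ had a positive limit, then $\B\le A$ would bound $\|u(t)-Q\|_{H^{2k+1}}$. This contradicts the continuation criterion. Hence $\la\to0$. By \eqref{mod} and \eqref{int}, $\xi$ and $g$ have limits $\xi_T$ and $g_T$.

Fix $x$ with $|x-\xi_T|=r_0$ small. As in \eqref{read}, but now as $t\to T$,
\[
r_0^\gamma\ip{w_1(t,x)}{g_T\nu}=\gamma\alpha(t)+O(C_Ar_0^\sigma)+o_{t\to T}(1).
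\]
The left side converges, because $\partial_tw_1(t,x)$ is bounded near $T$ by \eqref{pw}. Letting $r_0\to0$, we see that $\alpha(t)$ has a limit $\alpha_T\le-\ep/2$. So $(\la^\gamma)'\to\gamma\alpha_T$, which gives \eqref{rate} with $c=(\gamma|\alpha_T|)^{1/\gamma}$.

The bound $|v|_{2,\sigma}\le\delta$ gives \eqref{prof}. Since $\nabla u$ is bounded for $r\ge1$, it follows that $\la\|\nabla u\|_{L^\infty}\to\|\nabla U\|_{L^\infty}$. As $u_t$ is bounded in $H^1$, $u(t)-Q$ converges in $H^1$ to some $u_T-Q$. By \eqref{prof},
\[
|u_T(x)-g_TU_\infty(x-\xi_T)|\le C|x-\xi_T|^\sigma\qquad(|x-\xi_T|<1).
\]
In particular $u_T\notin VMO$, so $u_T-Q\notin H^{d/2}$. Weak compactness now shows that $\|u(t)\|_{\dot H^{d/2}}\to\infty$. \qed

\subsection{Proof of Theorem \ref{T2}}
The map
\[
\zeta\mapsto[\,1+\zeta\cdot\zeta:\ 2i\zeta:\ i(1-\zeta\cdot\zeta)\,]
\]
is a holomorphic chart $\mathbb C^d\to\mathbf Q^d$. In this chart the metric has a smooth potential $\psi$, namely a multiple of $\log(1+2|\zeta|^2+|\zeta\cdot\zeta|^2)$. The hemisphere $\overline{U(\R^d)}$ is the closed unit ball of $\R^d\subset\mathbb C^d$. By \eqref{boot}, \eqref{int}, \eqref{out} and Proposition \ref{data}(4), the solutions above stay within $C\delta+o(1)$ of the hemisphere. We may therefore assume that they take values in $\{|\zeta|<2\}$.

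Now fix a K\"ahler metric on $\N$. Choose holomorphic coordinates near a point in which it has a potential $\phi(z)=|z|^2+O(|z|^3)$. Take $\theta>0$ with $\theta|\psi|\le1$ on $\{|\zeta|\le5\}$, and put $\psi_\kappa(z)=\kappa^2(\theta\psi(z/\kappa)+9)$. For small $\kappa$, we have $\psi_\kappa>\phi$ on $\{|z|\le2\kappa\}$ and $\psi_\kappa<\phi$ on $\{4\kappa\le|z|\le5\kappa\}$.

A regularized maximum of $\psi_\kappa$ and $\phi$ (see \cite[Lemma I.5.18]{De}) is smooth and strictly plurisubharmonic. It equals $\psi_\kappa$ on the first set and $\phi$ on the second. It therefore defines a K\"ahler metric on $\N$ in the original class. In this metric $\{|z|<2\kappa\}$ is holomorphically isometric to $\{|\zeta|<2\}\subset\mathbf Q^d$, up to a constant factor.

A constant factor in the target metric does not change \eqref{SL}. Data close to the image of $u_*$ in $\N$ correspond to data close to $u_*$ in $\mathbf Q^d$. By uniqueness, their solutions are the images of the solutions in Theorem \ref{T1}. \qed

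\section*{Appendix}

{\bf Proof of Lemma \ref{prod}.}
Write the covariant derivatives extrinsically and apply at most $n$ further derivatives. On a rescaled ball we obtain products of a bounded function of $u$, factors $\nabla^au$, and factors $\nabla^aw_{j_i}$. Give $\nabla^au$ the level $a$ and $\nabla^aw_{j_i}$ the level $a+2j_i$. A factor of level $l$ is controlled in $H^{S-l}$ by $M$ or by $\|w_{j_i}\|_{H^{S-2j_i}}$. Since $j_i\le j-1$, each level is at most $n+2j\le S$. The sum of the levels is at most $S+2$.

Put $s=S-d/2$, so that $s>2$. Factors of level $l<s$ are bounded. If at most one factor has level $l\ge s$, the product is controlled in $L^2$. Otherwise, each such factor lies in $L^q$ whenever $(l-s)/d<1/q\le\frac12$, and the sum over these factors satisfies
\[
\sum\frac{l-s}d\le\frac{S+2-2s}d<\frac12 .
\]
H\"older's inequality again controls the product in $L^2$.

Undoing the scaling, the two spatial derivatives in $F$ contribute $\rho^{-2}$. So on each rescaled ball,
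\[
\rho^{2+\sum b_i}\|F\|_{H^n}\le C(M)\prod_i\rho^{b_i}\|w_{j_i}\|_{H^{S-2j_i}} .
\]
Square, sum over a covering with bounded overlap, and use $\ell^2\subset\ell^\infty$ for all factors but one. \qed

\end{document}
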